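# Every closed manifold carries a rigid finitely generated simple group of diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed connected smooth manifold $M$ of dimension $n\ge2$ we construct a finitely generated simple group $\Gamma\le \mathrm{Diff}^\infty(M)$ with the following property. Every nontrivial $C^1$ action of $\Gamma$ on a compact connected manifold of dimension at most $n$ is conjugate to a lift of the given action to a finite cover of $M$. The smooth structure is recovered as well. This settles, for these manifolds, a question of Kim, Koberda and de la Nuez González. It also gives groups of prescribed critical regularity on all of them.

## 1. Introduction

Kim, Koberda and de la Nuez González [KKN1] proved that the first-order theory of $\mathrm{Homeo}(M)$ determines a compact manifold $M$. They were motivated in part by a dynamical problem, whose smooth form is their Question 9.2:

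> Is there a finitely generated (or countable) group that acts faithfully by $C^k$ diffeomorphisms on a compact connected manifold $N$ with $\dim N=\dim M$ if and only if $N$ is diffeomorphic to $M$?

Finite covers are an unavoidable exception. For instance, every group of diffeomorphisms of $\mathbb{RP}^2$ lifts to $S^2$. We prove that they are the only exception.

Throughout, $M$ is a connected smooth manifold without boundary, of dimension $n\ge2$. The manifold $N$ is smooth, compact and connected, possibly with boundary, of dimension $d\ge1$.

**Theorem A.** *Let $M$ be closed. There is a finitely generated simple group $\Gamma\le\mathrm{Diff}_0^\infty(M)$ with the following property. Let $\Gamma\le\Gamma^+\le\mathrm{Homeo}(M)$, let $d<2n$, and let $\rho:\Gamma^+\to\mathrm{Diff}^1(N)$ be a homomorphism that is nontrivial on $\Gamma$. Then:*

1. *$d\ge n$, and there is a $\Gamma^+$-equivariant topological fibre bundle $\pi:N\to M$.*
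2. *If $d=n$, then $\pi$ is a finite covering, and $N$ is diffeomorphic to the corresponding smooth cover of $M$.*
3. *If $d=n$ and $\rho(\Gamma)\le\mathrm{Diff}^r(N)$ with $1<r\le\infty$, then $\pi$ is a local $C^r$ diffeomorphism.*

Theorem A rests on a structure theorem with no dimension restriction. Let $\mathrm{Conf}_m(M)$ be the space of $m$-element subsets of $M$.

**Theorem B.** *For every $M$, compact or not, there is a countable simple group $G\le\mathrm{Diff}_c^\infty(M)$ with the following property. For each nontrivial $C^1$ action of $G$ on any $N$, there is an equivariant map $S$ from $N$ to the finite subsets of $M$ such that $m=\max_y|S(y)|$ satisfies $1\le m\le d/n$. The set $N_m=\{y:|S(y)|=m\}$ is open, and $S:N_m\to\mathrm{Conf}_m(M)$ is a topological fibre bundle with compact fibre.*

**Corollary C.** *Let $M$ be closed, $d=n$ and $1\le k\le\infty$.*

1. *If $\pi_1M$ has no nontrivial finite quotient, then $\Gamma$ embeds in $\mathrm{Diff}^k(N)$ if and only if $N$ is diffeomorphic to $M$.*
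2. *In general, there is a countable subgroup of $\mathrm{Diff}^k(M)$, independent of $N$, that embeds in $\mathrm{Diff}^k(N)$ if and only if the whole group $\mathrm{Diff}^k(M)$ does.*

Part (2) is the most that any group acting on $M$ can achieve. By part (1), every exotic sphere carries a smooth faithful action of a finitely generated simple group that has no nontrivial $C^1$ action on the standard sphere of that dimension.

**Corollary D.** *For every closed $M$ and every real $r\ge1$, some finitely generated subgroup of $\mathrm{Diff}^r(M)$ embeds in no $\mathrm{Diff}^s(N)$ with $s>r$ and $d\le n$.*

**Corollary E.** *There is a finitely generated infinite simple group of homeomorphisms of $[0,1]$ all of whose $C^1$ actions on compact manifolds are trivial.*

### Previous results

*Full diffeomorphism groups.* Hurtado [Hur] proved the dimension bound and the covering statement for smooth actions of the whole group $\mathrm{Diff}_0^\infty(M)$. Chen and Mann [CM] proved the bundle statement for continuous actions of $\mathrm{Diff}_0^r(M)$. Theorem A obtains these conclusions, for compact $N$, from a finitely generated subgroup and with no continuity assumption.

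*First-order rigidity.* The smooth analogue of [KKN1] is proved in [KKN2]. Koberda and de la Nuez González [KN] treat locally approximating groups, which may be countable. As in Rubin's theorem, they assume that the action on $N$ already has many elements of small support.

*Finitely generated groups.* The closest result we know is due to Brown, Rodriguez Hertz and Wang [BRW1]. If a lattice in $\mathrm{SL}_{n+1}(\mathbb R)$ acts with infinite image by $C^r$ diffeomorphisms, $r>1$, on a closed $n$-manifold, then the manifold is $S^n$ or $\mathbb{RP}^n$ and the action is essentially projective.

*Critical regularity.* Dimension one is due to Kim and Koberda [KK]. Mann and Wolff [MW] gave another proof and proposed the route through rigidity that we follow. Escayola and Nyberg-Brodda [EN] treated $S^n$ and $\mathbb{RP}^n$ using [BRW1], and noted that no comparable rigidity theorem was available for general manifolds.

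We do not treat $M$ with boundary, or actions on $N$ that are merely continuous (Question 1.4 of [KKN1]).

### Method

Let $G_U$ be the part of $G$ supported in an open set $U$. The main step shows that no point of $N$ is moved by $2d+1$ groups $G_{U_i}$ with disjoint $U_i$. A quantitative form of Thurston stability [Th] keeps commuting random walks in these groups away from their fixed sets. Since there are only $d$ Lyapunov functionals, $d+1$ of the walks preserve a measure. Relative property (T) then forces more than $d$ independent functionals.

This gives the map $S$. A gluing argument then shows that the dyadic flows in $G$ act continuously, which gives the bundle structure.

## 2. The countable group

For open $U\subset M$, let $D(U)$ be the group of smooth diffeomorphisms isotopic to the identity through an isotopy compactly supported in $U$. We use two classical facts [Ban].

- If $U$ is nonempty and connected, then $D(U)$ is nonabelian and simple (Thurston).
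- The group $D(\bigcup U_i)$ is generated by the groups $D(U_i)$ (fragmentation).

We need three local models.

**Shells.** By Ghys and Sergiescu [GS], the interval $(0,1)$ has a smooth structure in which the standard action of Thompson's group is smooth. Let $F$ be the subgroup supported in $[\frac14,\frac34]$. It is finitely generated. Its commutator subgroup $F'$ is infinite and simple, and consists of the elements compactly supported in $(\frac14,\frac34)$ [CFP]. Fix an element $c$ of Thompson's group that is compactly supported in $(0,1)$, is the identity on $[\frac38,\frac58]$, and maps $[\frac14,\frac34]$ into its interior.

A *shell* is an open set $W\subset M$ smoothly identified with $S^{n-1}\times(0,1)$. Its *middle* is the connected set $V=S^{n-1}\times(\frac38,\frac58)$. Let $F$ and $c$ act on the second factor. Then $F\le D(W)$ and $F'\cap D(V)\ne1$. Also $c\in D(W\setminus K)$ for every compact $K\subset V$.

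**Lemma 2.1.** *Let $g\in D(V)$ and $F^g=gFg^{-1}$. Then $cF^gc^{-1}\le(F^g)'$. In any group containing $c$, $F$ and $F^g$, a normal subgroup that meets $F'$ nontrivially contains $F^g$.*

*Proof.* The first claim holds because $c$ commutes with $g$ and $cFc^{-1}\le F'$. The simple groups $F'$ and $(F^g)'$ share nontrivial elements supported outside $V$. So the normal subgroup contains $F'$, then $(F^g)'$, then $cF^gc^{-1}$, and hence $F^g$. ∎

**Affine groups.** Work in a chart. Identify the open unit ball with $\mathbb R^n$ by a radial diffeomorphism equal to $(1-s)\theta\mapsto e^{1/s}\theta$ for small $s>0$, where $\theta\in S^{n-1}$. A linear map $A$ and a translation by $t$ become, respectively,
$$(\theta,s)\mapsto\Big(\frac{A\theta}{|A\theta|},\frac{s}{1+s\log|A\theta|}\Big),\qquad
(\theta,s)\mapsto\Big(\frac{\theta+e^{-1/s}t}{|\theta+e^{-1/s}t|},\frac{s}{1+s\log|\theta+e^{-1/s}t|}\Big).$$
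Thus translations extend smoothly by the identity outside the ball. Linear flows are smooth on the closed ball, so they extend to compactly supported flows.

Consequently every $D(U)$ with $U\neq\emptyset$ contains a group $H$ generated by a normal subgroup $\mathbb Z^2$ of translations and two elements that act on $\mathbb Z^2$ by the elementary generators of $\mathrm{SL}_2(\mathbb Z)$. We call such an $H$ an *affine group*. It has a *wandering ball*, that is, a ball whose $\mathbb Z^2$-translates are pairwise disjoint.

**Flow boxes.** In a chart, let $\iota(x)=x/|x|^2$. Let $B$ be the image under $\iota$ of the ball with centre $2e_1$ and radius $\frac14$. Cut off the polynomial vector field $\iota_*\partial_1$ outside the unit ball, and let $g$ be its time-one map. The balls $g^k\bar B$, $k\ge0$, are disjoint and converge to the origin $p$. Put
$$\Delta=\{p\}\cup\bigcup_{k\ge0}g^k\bar B.$$

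Choose fields $X_1,\dots,X_n$, compactly supported in $B$, that equal $\partial_1,\dots,\partial_n$ on a smaller ball called the *core*. Denote their flows by $a_j^t$. On $B$, the map $g^k$ is translation by $ke_1$ conjugated by $\iota$. Hence each $C^\ell$ norm of $g^k_*X_j$ grows polynomially in $k$. So for $R\in\{2,4,8,\dots\}$ the field
$$\sum_{k\ge0}R^{-k}g^k_*X_j$$
is smooth and supported in $\Delta$. Let $h_{j,R}$ be its time-one map. The *elements of the flow box* are $g$, all $h_{j,R}$, and all $a_j^t$ with $t\in\mathbb Z[\frac12]$.

**Definition of $G$.** Fix a countable basis $\mathcal B$ of open balls in $M$. For each $U\in\mathcal B$ choose:

- countably many shells in $U$ whose middles cover $U$, with their $F$ and $c$;
- an affine group in $D(U)$;
- countably many flow boxes, with elements in $D(U)$, whose cores cover $U$.

Also fix one chart $U_0\cong\mathbb R^n$. For each $A\in\mathrm{GL}_n^+(\mathbb Q)$, choose an element of $D(U_0)$ equal to $A$ on the unit ball.

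Start with the countable group generated by all these elements, and repeat the following enlargement countably many times. For each finite union $U=U_1\cup\dots\cup U_k$ of members of $\mathcal B$, and each current element of $D(U)$, adjoin the factors of one fragmentation into elements of the $D(U_i)$. If $U$ is connected, then for each pair of nontrivial current elements $f,f'\in D(U)$, also adjoin conjugators in $D(U)$ that express $f'$ as a product of conjugates of $f^{\pm1}$.

Let $G$ be the union of these groups, and put $G_U=G\cap D(U)$. Since isotopies have compact support, the following hold for arbitrary open sets:

- **(G1)** $G_U$ is infinite and simple if $U$ is nonempty and connected.
- **(G2)** $G_{\bigcup U_i}$ is generated by the groups $G_{U_i}$.

The flow boxes show that $G_U$ fixes no point of $U$. They also show that closed $G$-invariant sets are open, so every $G$-orbit in $M$ is dense.

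**Lemma 2.2.** *Let $W$ be a chosen shell with middle $V$, and let $\gamma\in G_V$. There is a finitely generated $P\le G_W$ containing $\gamma$ such that:*

- **(P1)** *$cPc^{-1}\le P$, and every finite-dimensional linear representation of $P$ is trivial on $cPc^{-1}$.*
- **(P2)** *$P$ contains an affine group with the following property. If the vectors with finite $\mathbb Z^2$-orbit are dense in a unitary representation of $\langle P,c\rangle$, then $P$ acts trivially.*

*Proof.* Choose an affine group $H\le G_V$ with wandering ball $O$, noncommuting $b,b'\in G_O$, and $1\ne f_0\in F'\cap G_V$. By (G1), every element of $G_V$ is a product of $G_V$-conjugates of $f_0^{\pm1}$. So any finite subset of $G_V$ lies in a group
$$P=\langle F,F^{g_1},\dots,F^{g_k}\rangle,\qquad g_i\in G_V.$$
Choose $P$ to contain $\gamma$, $H$, $b$, $b'$, and conjugators that express $f_0$ as a product of conjugates of $[b,b']^{\pm1}$.

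Finitely generated linear groups are residually finite, by Mal'cev's theorem. So every linear representation of $P$ kills the infinite simple groups $F'$ and $(F^{g_i})'$. Lemma 2.1 now gives (P1).

For (P2), take $1\neq a\in\mathbb Z^2$. In the given representation $a^{j!}\to I$ strongly. Since $b$ commutes with $a^{j!}b'a^{-j!}$, the commutator $[b,b']$ acts trivially. Hence so does $f_0$, and by Lemma 2.1 so does $P$. ∎

## 3. Commuting random walks

Fix a Riemannian metric on $N$. Let $\mathcal A_1,\dots,\mathcal A_q$ be nonempty finite subsets of $\mathrm{Diff}^1(N)$ such that elements of different sets commute. Give $\Omega=\prod_i\mathcal A_i^{\mathbb Z}$ the uniform Bernoulli measure $\mathbb P$.

Let $T_i$ act on $(\omega,y)\in\Omega\times N$ by shifting the $i$-th sequence and replacing $y$ by $\omega_{i,0}y$. This defines an action $v\mapsto T^v$ of $\mathbb Z^q$. Write $Y_v=w_v(\omega)y$ for the $N$-coordinate of $T^v(\omega,y)$. Call a $\mathbb Z^q$-invariant probability measure *admissible* if it projects to $\mathbb P$.

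For an admissible measure, Oseledets' theorem for $\mathbb Z^q$-actions [BRW2] gives linear functionals $\lambda_1,\dots,\lambda_d$ on $\mathbb R^q$. They depend measurably and invariantly on $(\omega,y)$, and almost everywhere
$$\lim_{k\to\infty}\tfrac1k\log\|D_yw_{kv}(\omega)\|=\lambda(v):=\max_j\lambda_j(v)\qquad(v\in\mathbb Z^q).$$

**Lemma 3.1.** *Fix $v\in\mathbb Z^q$ and $\varepsilon>0$. At almost every point where $\lambda(v)<\varepsilon$,*
$$\max_{0\le k\le L}\operatorname{diam}\big(w_{kv}(\omega)B(y,e^{-\varepsilon L})\big)\to0\qquad(L\to\infty).$$

*Proof.* Put $\varphi_{\ell,\eta}(\omega,y)=\log^+\sup_{z\in B(y,\eta)}\|D_zw_{\ell v}(\omega)\|$. As first $\eta\to0$ and then $\ell\to\infty$, the functions $\ell^{-1}\varphi_{\ell,\eta}$ converge in $L^1$ to the invariant function $\lambda(v)^+$. So do their Birkhoff limits under $T^{\ell v}$, which are conditional expectations.

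Hence at almost every point in question there are $\ell,\eta,C$ and $0<\varepsilon'<\varepsilon$ such that
$$\sum_{j<k}\varphi_{\ell,\eta}\circ T^{j\ell v}\le C+\varepsilon'k\ell\quad\text{for all }k.$$
Take $L$ so large that $e^{C-(\varepsilon-\varepsilon')L}<\eta$. By induction on $k\le L/\ell$, the image of the ball under $w_{k\ell v}$ lies within $e^{C-(\varepsilon-\varepsilon')L}$ of $Y_{k\ell v}$. Intermediate times cost a bounded factor. ∎

The next lemma is a form of the invariance principle of Ledrappier and of Avila and Viana [AV]. The use of the common kernel of the Lyapunov functionals comes from work on Zimmer's conjecture [BFH].

**Lemma 3.2.** *The $N$-marginal $\nu$ of an ergodic admissible measure is invariant under all elements of $\mathcal A_i$, for all but at most $d$ indices $i$.*

*Proof.* Suppose $\mathcal A_i$ does not preserve $\nu$. It suffices to show that the functional $v\mapsto v_i$ lies in the span of the $\lambda_j$.

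If $\omega_{i,0}$ were independent of $Y_0$ and also independent of $Y_{e_i}=\omega_{i,0}Y_0$, every element of $\mathcal A_i$ would preserve $\nu$. If necessary, reverse the $i$-th time direction and invert $\mathcal A_i$. We may then assume that $\omega_{i,0}$ and $Y_0$ are not independent. So there is a continuous $\phi:\mathcal A_i\times N\to[-1,1]$ with
$$\sum_{a\in\mathcal A_i}\phi(a,y)=0\ \text{ for all }y,\qquad \beta:=\mathbb E\,\phi(\omega_{i,0},Y_0)>0.$$

Let $v\in\mathbb Z^q$ have $\ell=v_i>0$, and put
$$\Phi_L(\omega,y)=\sum_{k=0}^{L-1}\sum_{j=0}^{\ell-1}\phi\big(\omega_{i,k\ell+j},\,Y_{kv+je_i}\big).$$
By invariance, $\mathbb E\Phi_L=\beta\ell L$. On the other hand, for a fixed starting point $z\in N$, the summands are martingale differences under $\mathbb P$. Azuma's inequality gives
$$\mathbb P\big(\Phi_L(\omega,z)\ge\beta\ell L/2\big)\le e^{-\beta^2\ell L/8}.$$

Suppose that $\lambda(v)<\varepsilon<\beta^2\ell/(8d)$ for some $\varepsilon>0$. Choose $e^{-\varepsilon L}$-nets in $N$ with $O(e^{d\varepsilon L})$ points. By Borel–Cantelli, almost surely $\Phi_L(\omega,z)<\beta\ell L/2$ for all large $L$ and all net points $z$. Lemma 3.1 then gives $\limsup\Phi_L(\omega,y)/(\ell L)\le\beta/2$ almost everywhere. This is impossible for uniformly bounded functions of mean $\beta$.

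Thus $\lambda(v)\ge\beta^2v_i/(8d)$ whenever $v_i>0$. This extends to real $v$ by homogeneity and continuity. So $v_i$ vanishes on $\bigcap_j\ker\lambda_j$. ∎

**Lemma 3.3.** *Let an affine group $H$ act unitarily on a separable Hilbert space $\mathcal H$ in which no nonzero vector has finite $\mathbb Z^2$-orbit. Then $\mathcal H\otimes\overline{\mathcal H}$ does not have almost invariant vectors.*

*Proof.* The pair $(\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^2,\mathbb Z^2)$ has relative property (T) [BHV, §4.2]. So does $(H,\mathbb Z^2)$. Indeed, take a separable representation of $H$ without nonzero $\mathbb Z^2$-fixed vectors. Its maximal spectral type $\sigma$ is an $\mathrm{SL}_2(\mathbb Z)$-quasi-invariant measure on $\mathbb T^2\setminus\{0\}$. Write $\sigma_\xi$ for the spectral measure of a vector $\xi$. The 1-Lipschitz map $\xi\mapsto(d\sigma_\xi/d\sigma)^{1/2}$ would send almost invariant unit vectors to almost invariant unit vectors for $\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^2$ on $L^2(\sigma)$. These do not exist.

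Now suppose that $\xi_k$ are almost invariant Hilbert–Schmidt operators on $\mathcal H$ of norm one. By relative property (T), we may assume that they commute with $\mathbb Z^2$. Being compact, they vanish on the orthogonal complement of the joint eigenvectors of $\mathbb Z^2$.

Let $E_\chi$ be the projection onto the eigenspace of $\chi\in\mathbb T^2$. By hypothesis $E_\chi=0$ for torsion $\chi$. So the functions $\chi\mapsto\|\xi_kE_\chi\|_{HS}$ are almost $\mathrm{SL}_2(\mathbb Z)$-invariant unit vectors in $\ell^2$ of the non-torsion characters.

If $A$ fixes a non-torsion character, then $\det(A-I)=0$. So the stabilizer of such a character is unipotent, hence abelian. This $\ell^2$ representation is therefore weakly contained in the regular representation, contradicting the nonamenability of $\mathrm{SL}_2(\mathbb Z)$. ∎

Suppose that affine groups $H_1,\dots,H_q$ have commuting $C^1$ actions on $N$ that preserve a probability measure $\nu$. Let $\mathcal H_i\subset L^2(\nu)$ be the orthogonal complement of the vectors with finite orbit under $\mathbb Z^2\le H_i$. Let $Z_i\subset N$ be the smallest set, modulo null sets, outside which all functions in $\mathcal H_i$ vanish. Both $\mathcal H_i$ and $Z_i$ are invariant under $H_i$, and under every $\nu$-preserving diffeomorphism that commutes with $H_i$.

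The next lemma is in the spirit of Zimmer's discrete spectrum theorem for Kazhdan groups [Zi].

**Lemma 3.4.** *If $\nu(Z_1\cap\dots\cap Z_q)>0$, then $q\le d$.*

*Proof.* Let $\mathcal A_i$ be a finite symmetric generating set of the image of $H_i$ that contains the identity. Let $Q_i$ be its averaging operator on $L^2(\nu)\otimes\overline{L^2(\nu)}$. The $Q_i$ are commuting contractions. By Lemma 3.3, there is $\theta\in(0,1)$ such that each $Q_i$ has norm at most $\theta$ on $\mathcal H_i\otimes\overline{\mathcal H_i}$.

Use the admissible measure $\mathbb P\otimes\nu$. By Kakutani's random ergodic theorem, applied in each factor, invariant functions depend only on $y$ and are invariant under every $H_i$. This applies to each $\lambda(v)$.

Suppose $q>d$. At almost every point the $\lambda_j$ have a nonzero common kernel. Approximating by rational vectors and using countability, we find $v\in\mathbb Z^q\setminus\{0\}$ and an invariant set $X\subset\bigcap Z_i$ of positive measure on which
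$$\lambda(v)<\varepsilon:=\frac{\ell\,|\log\theta|}{2d},\qquad \ell=\max_j|v_j|.$$
Choose $i$ with $|v_i|=\ell$. Multiplication by $1_X$ preserves $\mathcal H_i$, so there is a unit vector $f\in\mathcal H_i\cap L^2(X)$.

Partition $X$ into $O(e^{d\varepsilon L})$ sets of diameter less than $e^{-\varepsilon L}$. Let $\Pi_L$ be the projection of $L^2(X)$ onto the functions constant on these sets. By Lemma 3.1,
$$\mathbb E\,\|(I-\Pi_L)(u\circ w_{Lv})\|^2\to0$$
whenever $u$ is the restriction to $X$ of a continuous function. By density this holds for $u=f$. Hence $\mathbb E\|\Pi_L(f\circ w_{Lv})\|^2\to1$.

However, for each unit vector $e$,
$$\mathbb E\,|\langle f\circ w_{Lv},e\rangle|^2=\Big\langle\prod_jQ_j^{|v_j|L}(f\otimes\bar f),\,e\otimes\bar e\Big\rangle\le\theta^{\ell L}.$$
Summing over an orthonormal basis of the range of $\Pi_L$ gives $\mathbb E\|\Pi_L(f\circ w_{Lv})\|^2=O(\theta^{\ell L/2})$. This is a contradiction. ∎

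## 4. Every point has finite support

Fix a nontrivial $C^1$ action of $G$ on $N$, written $(\gamma,y)\mapsto\gamma y$. Let $S(y)$ be the set of $x\in M$ such that $G_U$ moves $y$ for every neighbourhood $U$ of $x$. The map $S$ is equivariant, and (G2) gives
$$G_U\text{ fixes }y\iff U\cap S(y)=\emptyset.\tag{1}$$

For $P$ as in Lemma 2.2, fix a finite symmetric generating set $\Sigma$ containing $1$, and put
$$\delta(y)=\max_{s\in\Sigma}\operatorname{dist}(y,sy).$$
The triangle inequality gives $\operatorname{dist}(y,fy)\le C_f\delta(y)$ for $f\in P$. Also,
$$\delta(fy)\le C_f\,\delta(y)\quad\text{if }f\in P\text{ or }f\text{ centralizes }P.\tag{2}$$

**Lemma 4.1.** *For each $\varepsilon>0$ there is $\eta>0$ such that $\delta(y)\le\eta$ implies $\delta(c^{-1}y)\le\varepsilon\delta(y)$.*

*Proof.* We have
$$\delta(c^{-1}y)\le\operatorname{Lip}(c^{-1})\max_{s\in\Sigma}\operatorname{dist}(y,csc^{-1}y).$$
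If the lemma fails, there are $w\in cPc^{-1}$ and $y_k\to y$ with $0<\delta(y_k)\to0$, such that $\operatorname{dist}(y_k,wy_k)/\delta(y_k)$ is bounded away from zero. The point $y$ is fixed by $P$. In a chart at $y$, pass to a subsequence along which
$$b(f)=\lim_k\frac{fy_k-y_k}{\delta(y_k)}$$
exists for all $f\in P$. Then $b(ff')=b(f)+D_yf\,b(f')$. So $f\mapsto(D_yf,b(f))$ is a representation of $P$ by affine maps of $\mathbb R^d$. By (P1), $b(w)=0$, a contradiction. ∎

**Proposition 4.2.** *$|S(y)|\le2d$ for every $y\in N$.*

*Proof.* Suppose $S(y)$ contains $q=2d+1$ distinct points. Choose disjoint shells whose middles contain them. By (1) and Lemma 2.2, we get commuting groups $\Lambda_i=\langle P_i,c_i\rangle$ such that each $P_i$ moves $y$. Let $\Sigma_i$ and $\delta_i$ be as above, and put $\mathcal A_i=c_i\Sigma_i$. This set generates $\Lambda_i$.

*Step 1: a measure away from the fixed sets.* The set $O=\{z:\delta_i(z)>0\text{ for all }i\}$ is nonempty. Each $\mathcal A_i$ maps $O$ into itself, because $c_iP_ic_i^{-1}\le P_i$.

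By (2) and Lemma 4.1, there is $\eta>0$ such that for all $w\in\mathcal A_1\cdots\mathcal A_q$ and all $i$, the inequality $\delta_i(z)\le\eta$ implies $\delta_i(w^{-1}z)\le\frac12\delta_i(z)$. Therefore
$$\delta_i(wz)\ge\min\{\eta,\,2\delta_i(z)\}\quad\text{for all }z.$$
Put $K=\{z:\delta_i(z)\ge\eta\text{ for all }i\}$ and $T=T_1\cdots T_q$. Every forward $T$-orbit in $\Omega\times O$ enters the compact set $\Omega\times K$ and stays there.

Consider the $T$-invariant probability measures on $\Omega\times O$ that project to $\mathbb P$. They are all carried by $\Omega\times K$. They form a compact convex set, which is nonempty by Cesàro averaging and is preserved by every $T_i$. The Markov–Kakutani theorem gives an admissible measure on $\Omega\times K$. Since $\mathbb P$ is ergodic, we may pass to an ergodic component and keep these properties.

*Step 2: contradiction.* By Lemma 3.2, after renumbering, $\Lambda_1\times\dots\times\Lambda_{d+1}$ preserves a probability measure $\nu$ carried by $K$. We may take $\nu$ ergodic for this product. Each $P_i$ acts nontrivially on $L^2(\nu)$. So by (P2), the sets $Z_i$ attached to the affine groups $H_i\le P_i$ have positive measure.

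The set $Z_i$ is $\Lambda_j$-invariant for $j\ne i$. Hence the projection of $1_{Z_i}$ onto the $\Lambda_i$-invariant functions is invariant under the whole product, and is constant. Thus $Z_i$ is independent of the $\Lambda_i$-invariant set $\bigcap_{i<j\le d+1}Z_j$. It follows that
$$\nu(Z_1\cap\dots\cap Z_{d+1})=\prod_{i}\nu(Z_i)>0,$$
contradicting Lemma 3.4. ∎

## 5. Proof of Theorem B

Let $m=\max_y|S(y)|$. It is finite by Proposition 4.2, and positive by (1). For disjoint open sets $U_1,\dots,U_m$, the set
$$E=\{y:S(y)\text{ meets every }U_i\}$$
is open by (1), and it lies in $N_m$. Hence $N_m$ is open and $S$ is continuous on it. On $E$ we write $S$ as a map $\pi=(\pi_1,\dots,\pi_m):E\to\prod U_i$.

**Lemma 5.1.** *The map $S:N_m\to\mathrm{Conf}_m(M)$ is proper.*

*Proof.* Let $y_k\in N_m$ satisfy $y_k\to y\in N$ and $S(y_k)\to\{x_1,\dots,x_m\}$. We must show that each $x_i$ lies in $S(y)$.

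Suppose $x_1\notin S(y)$. Choose a shell $W$ whose middle $V$ contains $x_1$ and whose closure avoids $S(y)\cup\{x_2,\dots,x_m\}$. Choose $\gamma\in G_V$ moving $x_1$, and $P\ni\gamma$ as in Lemma 2.2.

For large $k$, the set $S(y_k)\cap W$ is a single point of $V$, and $\gamma$ moves it. By equivariance, $\delta(y_k)>0$. By (1), $c$ fixes $y_k$. Lemma 4.1 with $\varepsilon=\frac12$ now forces $\delta(y_k)>\eta$. So $P$ moves $y$, contradicting $W\cap S(y)=\emptyset$. ∎

Fix distinct points $x_1,\dots,x_m$ with disjoint neighbourhoods $U_i$. In each $U_i$ take a chosen flow box, with ball $B_i$, whose core contains $x_i$. The set $C=\pi^{-1}(\prod\bar B_i)$ is compact, and it is invariant under the dyadic flows of these boxes.

The gluing in the next proof is inspired by Epstein and Thurston [ET].

**Lemma 5.2.** *For each of these flows $a^t$ there is $\alpha>0$ such that $\sup_{y\in C}\operatorname{dist}(y,a^ty)=O(|t|^\alpha)$ as dyadic $t\to0$. Hence the flow extends to a continuous $\mathbb R$-action on $C$ with the same bound.*

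*Proof.* Say $a^t=a_j^t$ belongs to the first box, with data $B,g,p,\Delta$. Let $L\ge1$ be a Lipschitz constant for $g^{\pm1}$ on $N$. Choose a power of two $R\ge4L^2$, and put $h=h_{j,R}$. By (1):

- $h$ acts as $g^ka^{R^{-k}}g^{-k}$ on $g^kC$;
- $h$ acts as the identity on the open set $\{y\in E:\pi_1(y)\notin\Delta\}$.

Let $Z$ be the set of accumulation points of the sets $g^kC$ as $k\to\infty$. By Lemma 5.1, $Z$ is a compact subset of $E$, and $\pi_1=p$ on $Z$.

Let $O\subset E$ be a connected neighbourhood of $z_0\in Z$. The connected set $\pi_1(O)$ contains $p$ and meets some $g^k\bar B$. Since $g^k\bar B$ is open and closed in $\Delta$, we have $\pi_1(O)\not\subset\Delta$. So $z_0$ is a limit of points near which $h$ is the identity. Therefore $hz_0=z_0$ and $D_{z_0}h=I$.

In a chart, as $z\to z_0$, it follows that $h^{i+1}z-h^iz=(I+o(1))(hz-z)$ for $0\le i<R$. Summing, we obtain on a neighbourhood of $Z$
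$$\operatorname{dist}(z,h^Rz)\ge\tfrac R2\operatorname{dist}(z,hz).$$

Put $u_k=\sup_{y\in C}\operatorname{dist}(g^ky,g^ka^{R^{-k}}y)$. For large $k$, apply the last inequality to $z=g^{k+1}y$. Since $h^Rz=g^{k+1}a^{R^{-k}}y$, we get $\frac R2u_{k+1}\le Lu_k$. Consequently
$$\sup_{y\in C}\operatorname{dist}(y,a^{R^{-k}}y)\le L^ku_k=O\big((2L^2/R)^k\big)=O(2^{-k}).$$
A dyadic $t$ with $|t|<R^{-k}$ has a finite expansion in base $R$. The triangle inequality then bounds the displacement of $a^t$ on $C$ by $O(2^{-k})$. ∎

For $t\in\mathbb R^{nm}$, let $\mathbf a^t$ be the composition, in a fixed order, of the $nm$ extended flows at the times given by $t$. Put $x=(x_1,\dots,x_m)$. For $t$ in a small cube $Q$ and $y\in\pi^{-1}(x)$, continuity gives $\pi(\mathbf a^ty)=x+t$. Thus
$$Q\times\pi^{-1}(x)\to\pi^{-1}(x+Q),\qquad(t,y)\mapsto\mathbf a^ty,$$
is a homeomorphism. Its inverse reads $t$ from $\pi$ and applies $(\mathbf a^t)^{-1}$.

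So $S:N_m\to\mathrm{Conf}_m(M)$ is locally trivial, with compact fibres. The base is connected, so the fibres are nonempty. In particular an $nm$-cube embeds in $N$, and $nm\le d$. This proves Theorem B. ∎

## 6. The finitely generated simple group

From now on $M$ is closed.

**Lemma 6.1.** *$G$ is contained in a finitely generated simple subgroup $\Gamma$ of $D(M)$.*

*Proof.* We first place $G$ in a finitely generated group, using the commutator trick from work on distortion elements [CF].

Cover $M$ by finitely many wandering balls of affine groups. By fragmentation, it suffices to treat a countable subset of $D(O)$ for one such ball $O$. Let $a,b$ generate the corresponding $\mathbb Z^2$. By simplicity, $D(O)$ is generated by commutators $[\phi_X,\phi_Y]$ of time-one maps of fields compactly supported in $O$. So it suffices to treat a sequence $[\phi_{X_k},\phi_{Y_k}]$.

If the integers $n_k$ grow fast enough, the series $\sum n_k^{-1}a^k_*X_k$ and $\sum n_k^{-1}b^k_*Y_k$ converge in $C^\infty$. Let $u$ and $v$ be their time-one maps. The maps $a^{-k}u^{n_k}a^k$ and $b^{-k}v^{n_k}b^k$ restrict to $\phi_{X_k}$ and $\phi_{Y_k}$ on $O$. Outside $O$ they move disjoint sets of points. So their commutator is $[\phi_{X_k},\phi_{Y_k}]$, and it lies in $\langle a,b,u,v\rangle$.

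We now have finitely many elements generating a group that contains $G$. Fragment them into elements of groups $D(V)$, where each $V$ is the middle of a chosen shell. By simplicity, $D(V)$ is generated by conjugates of $F'\cap D(V)$. Hence $G$ lies in a group $\Gamma$ generated by finitely many groups $F^g$, where $F$ belongs to a chosen shell and $g\in D(V)$. This $\Gamma$ is finitely generated.

Let $K$ be a normal subgroup of $\Gamma$, and let $1\ne f\in K$. Choose a ball $U$ with $fU\cap U=\emptyset$, and noncommuting $b,b'\in G_U$. Then $[b,b']=[[b,f],b']\in K$. So $K$ contains the simple group $G$. By Lemma 2.1, $K$ contains each of the groups $F^g$. Hence $K=\Gamma$. ∎

**Proof of Theorem A(1).** The action of $\Gamma$ is faithful, so Theorem B applies to $G$. Since $d<2n$, we have $m=1$ and $d\ge n$. The set $N_1$ is nonempty and open, and it is compact by Lemma 5.1. So $N_1=N$, and $\pi=S:N\to M$ is a $G$-equivariant bundle.

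Let $f\in\Gamma^+$ and $y\in N$. Put $z=\rho(f)y$, $x=\pi(y)$ and $x'=\pi(z)$. Suppose $x'\ne f(x)$. Choose neighbourhoods $U\ni x$ and $U'\ni x'$ with $fU\cap U'=\emptyset$. Then $fG_Uf^{-1}$ and $G_{U'}$ commute.

Put $\pi'=\pi\circ\rho(f)^{-1}$. For open $O\subset U$, the set of points moved by $fG_Of^{-1}$ is $\pi'^{-1}(O)$. So $G_{U'}$ preserves each fibre of $\pi'$ over $U$. Likewise, $fG_Uf^{-1}$ preserves each fibre of $\pi$ over $U'$.

Take products of extended flows $\mathbf a^s$ from a flow box at $x'$ in $U'$, and $\mathbf b^t$ from one at $x$ in $U$. For small $s,t\in\mathbb R^n$,
$$(\pi,\pi')\big(\mathbf a^s\rho(f)\mathbf b^t y\big)=(x'+s,\ x+t).$$
This embeds a $2n$-cube in $N$, a contradiction. So $\pi$ is $\Gamma^+$-equivariant. ∎

## 7. Equal dimensions

Let $d=n$. By invariance of domain, local sections of $\pi$ have open images that miss $\partial N$. So $N$ is closed and $\pi$ is a finite covering. By Lemma 5.2, local sections are locally Hölder.

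Let $\psi:U_0=\mathbb R^n\to N$ be any section over the chart fixed in §2. The infinite simple group $G_{U_0}$ preserves each of the finitely many sheets. Hence, for $A\in\mathrm{GL}_n^+(\mathbb Q)$, the map $\hat A=\psi A\psi^{-1}$ agrees with an element of $\rho(G)$ on $\psi(\mathbb B)$, where $\mathbb B$ is the open unit ball. Use a chart of $N$ centred at $\psi(0)$, and let $\alpha$ be a Hölder exponent for $\psi$ near $0$.

We use a standard cone estimate. Let $f$ be a germ of $C^1$ diffeomorphism fixing $0$. Write $u=u^s+u^{cu}$ for the splitting according to the eigenvalues of $D_0f$ of modulus $<1$ and $\ge1$.

> **Cone estimate.** Given $\tau\in(0,1)$ and $\varepsilon>0$, there is a ball $W$ about $0$ with the following property. If $A_0,A_1,\dots$ lie in the closed convex hull of $\{D_zf:z\in W\}$, and $u\ne0$ satisfies $|A_k\cdots A_0u|=O(\tau^k)$, then $|u^{cu}|<\varepsilon|u^s|$.

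Indeed, in adapted norms, matrices close to $D_0f$ preserve the complementary cone, and on it they multiply $|u^{cu}|$ by at least a fixed $\tau'>\tau$. The estimate applies in particular to differences $f^kz-f^kz'$ of orbits that stay in $W$.

**Lemma 7.1.** *Let $e_1,\dots,e_n$ be a rational basis. Let $B_i$ halve $e_i$ and fix the other basis vectors. There are a real $\mu$ with $0<|\mu|<1$ and a basis $f_1,\dots,f_n$ such that $D_0\hat B_i$ multiplies $f_i$ by $\mu$ and fixes the other $f_j$. In particular, for $A=\frac12I$ we have $D_0\hat A=\mu I$.*

*Proof.* Orbits of $\hat A$ near $0$ are $O(2^{-\alpha k})$. By the cone estimate, all eigenvalues of $D_0\hat A$ have modulus less than one.

The map $\hat B_i$ fixes a topological hypersurface through $0$. By the implicit function theorem, $D_0\hat B_i-I$ therefore has rank at most one.

Triangularize the commuting matrices $D_0\hat B_i$ simultaneously over $\mathbb C$. Each has at most one diagonal entry different from $1$. Their product $D_0\hat A$ has no diagonal entry equal to $1$. So each has exactly one such entry $\mu_i$, and these occupy distinct positions. It follows that the matrices are simultaneously diagonalizable over $\mathbb R$. The $B_i$ are conjugate in $\mathrm{GL}^+_n(\mathbb Q)$, so the $\mu_i$ are equal. ∎

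### Proof of Theorem A(3)

It suffices to treat finite $r>1$. Let $f=\hat A$ for $A=\frac12I$. Since $D_0f=\mu I$, Sternberg linearization gives a germ of $C^r$ diffeomorphism $\Theta$ with $\Theta f\Theta^{-1}=\mu I$.

Here is the argument. After rescaling, $f$ is $C^r$-close to $\mu I$ on the unit ball. On $C^r$ maps vanishing to first order at $0$, the operator $u\mapsto\mu^{-1}u\circ f$ then has norm at most $|\mu|^{\min(r,2)-1}+o(1)<1$. Solve $u=\mu^{-1}f-\mathrm{id}+\mu^{-1}u\circ f$, and put $\Theta=\mathrm{id}+u$.

A $C^1$ germ commuting with $\mu I$ is linear. So $\chi=\Theta\psi$ conjugates the germ of every element of $\mathrm{GL}_n^+(\mathbb Q)$ to a linear germ. Extend $\chi$ to a homeomorphism of $\mathbb R^n$ by $\chi(x)=\mu^{-k}\chi(2^{-k}x)$ for large $k$. Then $\sigma(B)=\chi B\chi^{-1}$ is linear for rational $B$, and by continuity for all $B\in\mathrm{GL}_n^+(\mathbb R)$.

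The representation $\sigma$ is continuous, hence smooth. The identity $\chi(Bx)=\sigma(B)\chi(x)$ shows that $\chi$ is smooth and of constant rank on the orbit $\mathbb R^n\setminus\{0\}$. Being injective, it has full rank there.

This applies to each sheet. So the set of points of $M$ over which $\pi$ is a local $C^r$ diffeomorphism is nonempty. It is also open and $G$-invariant, so it is all of $M$. ∎

### Proof of Theorem A(2)

Now the action is only $C^1$. Let $\widetilde M$ be $N$ with the smooth structure pulled back from $M$. Regard $\psi$ as the identity map $\widetilde M\to N$. We will approximate it by a diffeomorphism.

*Step 1. At every $x\in\widetilde M$ there is a linear isomorphism $J_x$ such that, in charts,*
$$\angle\big(\psi(x')-\psi(x''),\,J_x(x'-x'')\big)\to0\quad\text{as }x',x''\to x,\ x'\ne x''.\tag{3}$$

Since $G$-orbits in $M$ are dense, it suffices to treat $x\in\mathbb B$, in each sheet. An *$e$-secant* is a vector $\psi(x'+te)-\psi(x')$ with $t>0$.

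Take a rational basis as in Lemma 7.1, and fix $\max(|\mu|,2^{-\alpha})<\tau<1$. Under iteration of $\hat B_i$, an $e_i$-secant near $0$ stays near $0$ and has length $O(2^{-\alpha k})$. By the cone estimate, all $e_i$-secants near $0$ lie in a narrow cone about $\mathbb Rf_i$.

Let $x$ be near $0$, and let $u$ be a limit of normalized $e_i$-secants at $x$. Every $D\hat B_i^k\,u$ is again such a limit, so it lies in that cone. Hence $|D\hat B_i^k\,u|=O(\tau^k)$. The vectors at $\psi(x)$ with this decay form a subspace, and by the cone estimate it is at most a line. The set of pairs $(x',t)$ near $(x,0)$ with $t>0$ is connected. So the $e_i$-secants at $x$ have a single limiting ray, which is close to $\pm\mathbb R_+f_i$.

Transport this conclusion by the maps $2^{-k}I$. At every $x\in\mathbb B$, each rational $e\ne0$ then has a limiting ray $\mathfrak r_e$, and the rays of any rational basis are linearly independent.

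Convolve $\psi$ near $x$ with a radially decreasing bump function of radius $\varepsilon$, and let $D_\varepsilon$ be the derivative at $x$. Pairing points by reflection in $e^\perp$ writes $D_\varepsilon e$ as a positive integral of $e$-secants. So for small $\varepsilon$ it is nonzero, and its direction tends to $\mathfrak r_e$.

Let $J$ be a limit point of $D_\varepsilon/\|D_\varepsilon\|$. Then $J\ne0$, and $Je\in\mathfrak r_e\cup\{0\}$ for rational $e\neq0$. If $Je=0$, choose a rational $e'$ with $Je'\ne0$. Then $\mathfrak r_{e+e'}=\mathfrak r_{e'}$, contradicting independence. So $Je$ spans $\mathfrak r_e$ for each rational $e\ne0$, and $J$ is invertible.

Every direction is interior to an arbitrarily narrow cone spanned by a rational basis. A short segment in a nearby direction can be replaced by a chain of short segments in those basis directions. Adding their secants proves (3).

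*Step 2. Smoothing.* Embed $N$ in a Euclidean space, with nearest-point retraction $p$ defined near $N$. Choose smooth fields $X_1,\dots,X_\ell$ that span every tangent space of $\widetilde M$, with flows $\phi_j^t$. Choose an even bump function $\kappa$ of integral one, supported in $[-1,1]$ and nonincreasing on $[0,1]$. Put
$$R_ju=\int u\circ\phi_j^{\varepsilon t}\,\kappa(t)\,dt.$$
Let $\psi_\varepsilon$ be the average of $R_{j_1}\cdots R_{j_\ell}\psi$ over all orderings of the indices. For small $\varepsilon$, each composition of the flows is a submersion in the time variables. So $\psi_\varepsilon$ is smooth. It tends uniformly to $\psi$.

Fix $x_0$ and a chart about it. For $v\ne0$, let $K(v)$ be the closed convex cone of vectors within angle $\pi/4$ of $J_{x_0}v$. Let $x$ be near $x_0$ and $\varepsilon$ small. The flows involved are $C^1$-close to the identity. So by (3), the derivative at $x$ of each term of $\psi_\varepsilon$ sends $v$ into $K(v)$.

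Choose $j$ with $X_j(x_0)\ne0$. The formula
$$X_j(R_ju)(x)=\frac1\varepsilon\int_0^1\big(u(\phi_j^{\varepsilon t}x)-u(\phi_j^{-\varepsilon t}x)\big)\,|\kappa'(t)|\,dt$$
shows that the orderings beginning with $j$ contribute a nonzero vector of $K(X_j(x))$. Hence $\zeta=D_x\psi_\varepsilon X_j(x)\ne0$.

If $D_x\psi_\varepsilon v=0$ with $v\ne0$, then $\zeta\in K(X_j(x)+sv)$ for all large $|s|$. This gives $\zeta\in K(v)\cap K(-v)=\{0\}$, a contradiction. So $D_x\psi_\varepsilon$ is injective.

The derivative of $p$ at $\psi_\varepsilon(x)$ is close to the orthogonal projection onto the image of $J_{x_0}$. It therefore kills no nonzero vector of any $K(v)$. By compactness, $p\circ\psi_\varepsilon:\widetilde M\to N$ is a local diffeomorphism for small $\varepsilon$, hence a covering. It is homotopic to a homeomorphism, so it is a diffeomorphism. ∎

## 8. Proofs of the corollaries

**Corollary C.** Part (1) follows from Theorem A(2), because $M$ has no nontrivial connected finite cover.

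For (2), note that $M$ has only countably many connected finite covers. Each diffeomorphism has finitely many lifts to a given one. By compactness, if the action of $\mathrm{Diff}^k(M)$ does not lift to a cover, then the action of some finitely generated subgroup does not lift. Let $\Gamma^+$ be generated by $\Gamma$ and one such subgroup for each such cover.

If $\Gamma^+$ embeds in $\mathrm{Diff}^k(N)$, then by Theorem A, $N$ is diffeomorphic to a cover to which $\Gamma^+$ lifts. So $\mathrm{Diff}^k(M)$ lifts to it as well. The converse is immediate. ∎

**Corollary D.** Take $f\in\mathrm{Diff}^r(M)$ that is not $C^s$ for any $s>r$, and put $\Gamma^+=\langle\Gamma,f\rangle$. By Theorem A, an embedding $\rho:\Gamma^+\to\mathrm{Diff}^s(N)$ with $s>r$ and $d\le n$ gives a surjective local $C^s$ diffeomorphism $\pi$ with $\pi\rho(f)=f\pi$. Then $f$ is $C^s$, a contradiction. ∎

**Corollary E.** Let $G^{(n)}$ be the group of Theorem B for $M=\mathbb R^n$. Thurston stability [Th] says that a nontrivial finitely generated group of $C^1$ germs with identity derivative surjects onto $\mathbb Z$. For a nontrivial finitely generated subgroup of $G^{(n)}$, apply this at a boundary point of the interior of its fixed set. It follows that $G^{(n)}$ is locally indicable, and hence left-orderable by the Burns–Hale theorem.

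So $\bigoplus_{n\ge2}G^{(n)}$ is countable and left-orderable. By Darbinyan and Steenbock [DS], it embeds in a finitely generated simple left-orderable group. That group acts faithfully on $[0,1]$. Any action of it on a compact manifold preserves each component. A nontrivial $C^1$ action on a component of dimension $d$ would be faithful, which contradicts Theorem B for $n>d$. ∎

## References

- [AV] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).
- [Ban] A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.
- [BFH] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)*, Ann. of Math. 196 (2022).
- [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.
- [BRW1] A. Brown, F. Rodriguez Hertz, Z. Wang, *Boundary actions by higher-rank lattices*, arXiv:2405.16202.
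- [BRW2] A. Brown, F. Rodriguez Hertz, Z. Wang, *Smooth ergodic theory of $\mathbb Z^d$-actions*, J. Mod. Dyn. 19 (2023).
- [CF] D. Calegari, M. Freedman, *Distortion in transformation groups*, Geom. Topol. 10 (2006).
- [CFP] J. Cannon, W. Floyd, W. Parry, *Introductory notes on Richard Thompson's groups*, Enseign. Math. 42 (1996).
- [CM] L. Chen, K. Mann, *Structure theorems for actions of homeomorphism groups*, arXiv:1902.05117.
- [DS] A. Darbinyan, M. Steenbock, *Embeddings into left-orderable simple groups*, J. London Math. Soc. 105 (2022).
- [EN] M. Escayola, C.-F. Nyberg-Brodda, *Finitely generated groups of diffeomorphisms with prescribed critical regularity in every dimension*, arXiv:2609.12919.
- [ET] D. Epstein, W. Thurston, *Transformation groups and natural bundles*, Proc. London Math. Soc. 38 (1979).
- [GS] É. Ghys, V. Sergiescu, *Sur un groupe remarquable de difféomorphismes du cercle*, Comment. Math. Helv. 62 (1987).
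- [Hur] S. Hurtado, *Continuity of discrete homomorphisms of diffeomorphism groups*, Geom. Topol. 19 (2015).
- [KK] S.-h. Kim, T. Koberda, *Diffeomorphism groups of critical regularity*, Invent. Math. 221 (2020).
- [KKN1] S.-h. Kim, T. Koberda, J. de la Nuez González, *First order rigidity of homeomorphism groups of manifolds*, arXiv, February 2023.
- [KKN2] S.-h. Kim, T. Koberda, J. de la Nuez González, *Elementary equivalence and diffeomorphism groups of smooth manifolds*, arXiv:2507.07427.
- [KN] T. Koberda, J. de la Nuez González, *Locally approximating groups of homeomorphisms of manifolds*, arXiv:2410.16108.
- [MW] K. Mann, M. Wolff, *Reconstructing maps out of groups*, arXiv:1907.03024.
- [Th] W. Thurston, *A generalization of the Reeb stability theorem*, Topology 13 (1974).
- [Zi] R. Zimmer, *Spectrum, entropy, and geometric structures for smooth actions of Kazhdan groups*, Israel J. Math. 75 (1991).
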